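\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\si}{\sigma}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}
\begin{center}
{\Large\bf Asymptotics of the emptiness formation probability\\[2pt]
of the XXZ chain in a magnetic field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We find the large gap asymptotics, including the constant term, for the ground state of the XXZ spin chain with any anisotropy $-1<\Delta\le1$ in any nonzero magnetic field below saturation. The power-law exponent does not depend on the field, and it has the value that Korepin, Lukyanov, Nishiyama and Shiroishi conjectured at zero field.

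\section{Introduction}
Let
\[
H=\sum_{j=1}^L\left(\si^x_j\si^x_{j+1}+\si^y_j\si^y_{j+1}+\Delta\si^z_j\si^z_{j+1}\right),
\qquad \Delta=\cos\pi\nu,\quad 0\le\nu<1,
\]
be the XXZ Hamiltonian on a ring of even length $L$. Take its lowest state with $N$ down spins, and let $L\to\infty$ with $N/L\to d\in(0,1/2)$. This gives the ground states of the chain in a nonzero magnetic field below saturation. The emptiness formation probability $P(n)$ is the limiting probability that $n$ consecutive sites carry no down spin. We prove the following.

\begin{theorem}
For all $-1<\Delta\le1$ and $0<d<1/2$, as $n\to\infty$,
\begin{equation}\label{main}
\ln P(n)=-\kappa n^2-\gamma\ln n+\chi+o(1),\qquad
\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)},
\end{equation}
where $\kappa$ and $\chi$ are given by \eqref{kab} and \eqref{chi} below.
\end{theorem}

A function of $\om$ will also denote the Fourier multiplier obtained by setting $\om=-i\,d/du$. At $\nu=0$ all formulae are understood as limits. Put
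\begin{gather*}
p'(u)=\frac{\nu\sin\pi\nu}{\cosh\nu u-\cos\pi\nu},\qquad
m(\om)=2\cosh\pi\om\,\frac{\sinh(\pi\om(1-\nu)/\nu)}{\sinh(\pi\om/\nu)},\qquad K=m-1,\\
\La_b=\om\coth b\om,\qquad \La=m\La_{2\pi},\qquad
\Sigma=\La_\pi-\La=\om\,\frac{\cosh(\pi\om(1-2\nu)/\nu)}{\sinh(\pi\om/\nu)}.
\end{gather*}
The Fermi interval $I=[-q,q]$ is fixed by $\int\rho=d$, where $\rho$ is supported on $I$ and solves $(1+K)\rho=p'/2\pi$ there. Let $\eta\in H^{1/2}(\R)$ be the solution of
\begin{equation}\label{eta}
\La\eta=p'\quad\mbox{on }(-q,q),\qquad \eta=0\quad\mbox{off }I.
\end{equation}
Parametrize $I$ by $\cos\vt=\tanh(u/2)/\tanh(q/2)$, $0\le\vt\le\pi$. Let $e_k=\sqrt{2/\pi k}\,\sin k\vt$, and let $\cK$ be the matrix $\langle e_k,\Sigma e_l\rangle$, $k,l\ge1$. Then
\begin{equation}\label{kab}
\kappa=\frac1{4\pi}\int_I\eta p'du,\qquad
\alpha=\frac1{2\pi}\int_I\eta\cosh u\,du,\qquad
\beta=\lim_{u\uparrow q}\frac{\eta}{\sin\vt},
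\end{equation}
\begin{equation}\label{chi}
\begin{split}
\chi={}&\frac1{12}\ln2+3\zeta'(-1)-\frac14\ln\frac\beta2+\Big(\frac14-\gamma\Big)\ln\alpha+C_\nu\\
&-\ln\det(1+K)_{L^2(I)}-\frac12\ln\det(1-\cK).
\end{split}
\end{equation}
Here $\zeta$ is the Riemann zeta-function and, with $\ell(y)=\frac1{2\pi}\int_\R e^{i\om y}\ln m(\om)\,d\om$,
\[
C_\nu=2\int_0^\infty y\ell(y)^2dy-\frac2\pi\int_\R\ln m(\om)\,\Re\frac{\Gamma'}{\Gamma}\Big(\frac12+i\om\Big)d\om.
\]

At $\Delta=0$ the down spins are free fermions, $P(n)$ is a Toeplitz determinant on an arc, and \eqref{main} is due to Widom \cite{W}. The corresponding constant for the sine-kernel determinant, predicted by Dyson, was established in \cite{Kr,Ehr,DIKZ}. Deift, Its and Krasovsky \cite{DIK} did the same for the Airy-kernel determinant. All of these are gap probabilities of determinantal processes.

The extension to interacting integrable models has been a goal of the Riemann-Hilbert approach \cite{IIKS,DIZ} since the 1990s. By means of Korepin's dual fields \cite{Kor87}, the gap probability becomes a vacuum average of Fredholm determinants, which leads to operator-valued Riemann-Hilbert problems \cite{EFIK,IKW,IK}. Two obstacles then appear: these problems are hard to solve, and their asymptotics cannot simply be averaged. For the Bose gas, Its, Korepin and Waldron \cite{IKW} arrived in this way at a conjecture for the leading term. Recently Khanikati and Abanov \cite{KA} used dual fields to derive formally an integral equation for that term; \eqref{eta} plays the same role for the chain. Further work on the Bose gas and on the hydrodynamic approach is in \cite{HZ,AK}. We make no claim about the Bose gas.

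For the XXZ chain, most of what is known concerns zero field. There the form \eqref{main}, with explicit $\kappa$ and with the exponent $\gamma$ above, was conjectured in \cite{KLNS}, and the constant was estimated numerically. The rate was also obtained by a saddle point argument \cite{KMST2}. At $\Delta=1/2$ there is an exact product formula \cite{KMST1}. Upper and lower bounds of Gaussian order were proved in \cite{CNS}. We know of no earlier proof of the exponent, and of no formula for the constant, at general $\Delta$ in any field.

We proceed as follows. The dual field is realized as a real Gaussian process $\vp$. Then $P(n)$ is proportional to $\E\,\cD(np+i\vp)$, where $\cD(\psi)$ is a Fredholm determinant depending on a phase $\psi$. The main point is the inequality \eqref{key}, which bounds $|\cD(\psi+i\vp)|/\cD(\psi)$, for \emph{all} real $\psi$, by an integrable function of $\vp$ alone. It comes from a reflection symmetry of the Izergin determinant. After a shift of $\vp$ (cf.\ the formal computations in \cite{Sl,KA}), it reduces the problem to real phases. For these, $\cD(\psi)$ is the determinant of a positive operator and can be compared with a determinant of sine-kernel type, so that a $2\times2$ Riemann-Hilbert problem suffices. That problem is treated by the scheme of \cite{DIKZ,DIK} and produces the power $n^{-1/4}$. The comparison produces the square of a Wiener-Hopf determinant on an interval of length about $2\ln n$, which accounts for the rest of $\gamma$.

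Section 2 contains the Gaussian representation and the inequality. In Section 3 we show that $\eta$ is positive. Sections 4 and 5 treat real phases, and Section 6 completes the proof.

\medskip\noindent{\bf Remark.}
The proof needs $q<\infty$, so it does not settle the conjecture of \cite{KLNS} at zero field. It does suggest the value of the constant there. A formal Wiener-Hopf evaluation of \eqref{chi} as $q\to\infty$, which we neither justify nor use, gives the limit
\[
\chi_\infty=\Big(\frac{3\gamma}2-\frac16\Big)\ln2+3\zeta'(-1)+C_\nu
+\int_0^\infty\!\ell(y)\Big(\frac1{1+e^{y/4}}-\gamma e^{-y/4}-\big(\tfrac14-\gamma\big)e^{-y}-\tfrac32y\ell(y)\Big)dy.
\]
Numerically, $e^{\chi_\infty}\approx0.7747$ at $\Delta=1/2$ and $0.8410$ at $\Delta=1$. The exact zero-field values of $P(6)$ in \cite{KMST1,BKS} give $6^\gamma e^{36\kappa}P(6)\approx0.7745$ and $0.8413$.

\section{Representation of $P(n)$ as a Gaussian average}
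\subsection{The finite chain}
Write $[y]=\frac2\nu\sin\frac{\nu y}2$ and
\[
e^{ip(u)}=\frac{[\pi+iu]}{[\pi-iu]},\qquad h(u)=\frac{[2\pi+iu]}{[2\pi]},\qquad t(u)=\frac1{[-iu]\,h(u)}.
\]
Then $t(u+i\pi)=p'(u)$, and this function has Fourier transform $\pi m/\cosh\pi\om$. Hence the positive operators $M_\pm=m/(1+e^{\mp2\pi\om})$ have kernels $\frac1{2\pi}t(\pm(u-v)+i0)$. The convolution kernel of $K$ is given by
\[
2\pi K(u)=t(u)+t(-u)=\frac1i\frac d{du}\ln\frac{h(u)}{h(-u)}=\frac{\nu\sin2\pi\nu}{\cosh\nu u-\cos2\pi\nu}.
\]
By a \emph{phase} we mean a function analytic near $I$, taken modulo constants. For a phase $\psi$ define, on $L^2(I)$,
\[
1+V_\psi=M_-+e^{i\psi}M_+e^{-i\psi},\qquad \cD(\psi)=\det(1+V_\psi).
\]
The kernel $V_\psi(u,v)=\frac1{2\pi}\big(t(v-u)+t(u-v)e^{i\psi(u)-i\psi(v)}\big)$ is analytic.

For integers $x_1<\dots<x_N$ the Bethe function is
\[
\Psi_\bu(x)=\prod_{j}\frac{[2\pi]^{1/2}}{[\pi-iu_j]}\sum_{\si\in S_N}\operatorname{sgn}\si\prod_{j<k}h(u_{\si j}-u_{\si k})\prod_je^{ix_jp(u_{\si j})}.
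\]
Put $h(\bu,\bv)=\prod_{j,k}h(u_j-v_k)$. We use three known facts.
\begin{enumerate}
\item[(a)] \cite{YY,Koz} Up to signs, the components of the ground state are $\Psi_\bu(x)$, $0\le x_j<L$. The $u_j$ are real and distinct, and $e^{i\theta(u_j)}=(-1)^{N-1}$, where
$e^{i\theta(u)}=e^{iLp(u)}\prod_kh(u_k-u)/h(u-u_k)$.
As $L\to\infty$, we have $\max|u_j|\to q$ and $L^{-1}\sum\delta_{u_j}\to\rho\,du$, and $\rho>0$ on $I$.
\item[(b)] \cite{Kor82} The squared norm of this vector is $h(\bu,\bu)\det\big(\theta'(u_j)\delta_{jk}+2\pi K(u_j-u_k)\big)$.
\item[(c)] (The Izergin determinant \cite{Iz}, in the form proved in \cite{CCP}.) For $u_j$ and $-v_j$ in the strip $\Omega_\pi$, where $\Omega_b=\{0<\Im u<b\}$,
\begin{equation}\label{half}
\sum_{0\le x_1<\dots<x_N}\Psi_\bu(x)\Psi_{-\bv}(x)=h(\bu,\bv)\det t(u_j-v_k).
\end{equation}
\end{enumerate}
Note that $\Psi_{-\bv}=\overline{\Psi_{\bar\bv}}$. By (a), the measure $\mu_L=\sum_j2\pi\theta'(u_j)^{-1}\delta_{u_j}$ is positive for large $L$ and tends weakly to Lebesgue measure on $I$.

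Let $\vp$ be the centered real Gaussian process with $\vp(0)=0$ whose derivative is stationary with covariance operator $2\pi\Sigma$. This operator has the convolution kernel $(\ln|h|^2)''$. So for every finitely supported real measure $\epsilon$ of total mass zero,
\begin{equation}\label{gauss}
\E\exp\int\vp\,d\epsilon=\exp\Big(-\iint\ln h(u-v)\,d\epsilon(u)d\epsilon(v)\Big).
\end{equation}
Since $\Sigma(\om)$ decays exponentially, $\vp$ is almost surely analytic in a fixed strip. We write $\|\vp\|$ for its supremum over a small fixed complex neighborhood of $J=[-q-1,q+1]$. This random variable has Gaussian tails.

\begin{lemma}\label{L1}
For large $L$, the probability that $n$ consecutive sites of the finite chain carry no down spin is
$\E\det(1+V_{np+i\vp})_{L^2(\mu_L)}/\det(1+K)_{L^2(\mu_L)}$.
\end{lemma}
\pf This is Korepin's argument \cite{Kor87}. Let $L'=L-n$. Summing geometric series gives
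\[
\sum_{0\le x_1<\dots<x_N<L'}\prod_jy_j^{x_j}=\sum_{k=0}^NJ_+(y_1,\dots,y_k)\,(y_{k+1}\cdots y_N)^{L'}J_-(y_{k+1},\dots,y_N),
\]
where $J_+$ and $J_-$ are the rational functions obtained by summing over increasing sequences of nonnegative and of negative integers, respectively. Apply this to $\sum\Psi_\bu\Psi_{-\bv}$ for generic real $\bv$. Group the terms by the index sets $A$, $B$ of the $u_j$, $v_j$ that enter $J_-$. The reflection $x\mapsto-1-x$ takes $\Psi_\bu$ to $\pm\Psi_{-\bu}$, so \eqref{half} evaluates both factors. The term $(A,B)$ is
\[
\pm e^{iL'\int p\,d\epsilon}\;h(\bu_{A^c}\cup\bv_B,\;\bu_A\cup\bv_{B^c})\det_{A^c\times B^c}t(u_j-v_k)\det_{A\times B}t(v_k-u_j),
\]
with $\epsilon=\sum_A\delta_{u_j}-\sum_B\delta_{v_k}$ and with the sign of the Laplace expansion. As measures, the two arguments of $h$ are $\bu-\epsilon$ and $\bv+\epsilon$. By \eqref{gauss} the total is therefore
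\[
h(\bu,\bv)\,\E\det\Big(t(u_j-v_k)+t(v_k-u_j)\frac{r(u_j)}{r(v_k)}\Big),\qquad
r(u)=e^{iL'p(u)+\vp(u)}\prod_k\frac{h(u_k-u)}{h(u-v_k)}.
\]
As $\bv\to\bu$ we have $r\to e^{i\theta-i\psi}$ with $\psi=np+i\vp$. By (a), the entries tend to $\theta'(u_j)\delta_{jk}+2\pi V_\psi(u_k,u_j)$. Now divide by (b). $\Box$

\subsection{Quadratic forms}
For $0<b\le\infty$, the coordinate $x=\tanh\frac{\pi u}{2b}/\tanh\frac{\pi q}{2b}$ maps $\Omega_b$ onto the upper half-plane and $I$ onto $[-1,1]$. With $x=\cos\vt$, expand a real phase as $\psi=\sum_{k\ge1}\psi_k\cos k\vt$, and put
\[
\tilde\psi=\sum\psi_k\sin k\vt=\beta_\psi(x)\sqrt{1-x^2},\qquad
f_\psi=\frac12\sum\psi_k\big(x-\sqrt{x^2-1}\big)^k.
\]
We extend $\tilde\psi$ by zero off $I$. The function $f_\psi$ is bounded and analytic off $[-1,1]$, with boundary values $(\psi\mp i\tilde\psi)/2$ from above and below. Thus $-2\Im f_\psi$ is the Poisson integral of $\tilde\psi$ in $\Omega_b$, and the Cauchy-Riemann equations give $\La_b\tilde\psi=\psi'$ on $I$. The function $\beta_\psi$ is analytic near $[-1,1]$, and
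\begin{equation}\label{beta}
\beta_\psi(y)=\frac1{2\pi i}\oint\frac{\psi(x)\,dx}{(x-y)\sqrt{x^2-1}}
=\frac1\pi\int_{-1}^1\frac{\psi(x)-\psi(y)}{x-y}\frac{dx}{\sqrt{1-x^2}}.
\end{equation}
Define
\[
\cE_b(\psi)=\frac18\sum k\psi_k^2=\frac1{4\pi}\int_I\tilde\psi\psi'du=\frac1\pi\iint_{\Omega_b}|f_\psi'|^2.
\]
The first expression extends $\cE_b$ to a quadratic form on complex phases. We write $\cE=\cE_\pi$ and $\cE_*=\cE_{\pi/\nu}$. Unless stated otherwise, $b=\pi$.

The functions $e_k=\sqrt{2/\pi k}\sin k\vt$ are an orthonormal basis, for the form $\La_b$, of the $H^{1/2}$ functions supported on $I$. We have $\cE_b(\vp)=\frac12\sum\xi_k^2$, where the variables $\xi_k=(2\pi)^{-1/2}\int e_k\vp'$ have the covariance matrix $\cK_b=(\langle e_k,\Sigma e_l\rangle)$. Its entries decay exponentially. For $b\le\pi/\nu$ we have $\Sigma(\om)<\La_b(\om)$ when $\om\ne0$, and hence $\|\cK_b\|<1$. Consequently
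\begin{equation}\label{int}
\E e^{\cE(\vp)}=\det(1-\cK)^{-1/2},\qquad \E e^{s\cE_*(\vp)}<\infty\quad\mbox{for some }s>1.
\end{equation}
This subsection and the next apply to any $q$, and so also to the interval $J$.

\subsection{A bound for complex phases}
\begin{lemma}\label{L2}
For all real phases $\psi$ and $\vp$, we have $\cD(\psi)>0$ and
\begin{equation}\label{key}
|\cD(\psi+i\vp)|\le e^{\cE_*(\vp)}\cD(\psi).
\end{equation}
The singular values $s_j$ of $\tilde V=e^{\vp/2}V_{\psi+i\vp}e^{-\vp/2}$ satisfy $\prod_{j\le k}(1+s_j)\le C^ke^{\cE_*(\vp)}$, where $C$ depends only on $\nu$.
\end{lemma}
\pf Take $b=\pi/\nu$ and $f=f_\vp$, so that $\vp=f+\bar f$ on $I$. The range of $M_+^{1/2}$ on $L^2(\R)$ is the Hardy space of $\Omega_\pi$, which is invariant under multiplication by $f$. So there is a bounded operator $A$ with $M_+^{1/2}A=fM_+^{1/2}$. For $Z_+=e^{-A}e^{A^*}$ we get
\[
M_+^{1/2}Z_+M_+^{1/2}=e^{-f}M_+e^{\bar f}.
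\]
We claim that
\begin{equation}\label{wedge}
\|{\wedge^k}Z_+\|\le e^{\cE_*(\vp)/2}\qquad\mbox{for every }k.
\end{equation}

For $z\in\Omega_\pi$ define $\mathsf k_z$ by $\langle F,\mathsf k_z\rangle=\sqrt{2\pi}(M_+^{1/2}F)(z)$. Then $\langle\mathsf k_w,\mathsf k_z\rangle=t(z-\bar w)$ and $A^*\mathsf k_z=\overline{f(z)}\,\mathsf k_z$. The products $\mathsf k_\bz=\mathsf k_{z_1}\wedge\dots\wedge\mathsf k_{z_k}$ span a dense subspace, and
\begin{equation}\label{el}
\langle\mathsf k_\bw,\mathsf k_\bz\rangle=\det t(z_j-\bar w_l),\qquad
\langle{\wedge^k}Z_+\mathsf k_\bw,\mathsf k_\bz\rangle=e^{\sum\overline{f(w_j)}-\sum f(z_j)}\det t(z_j-\bar w_l).
\end{equation}
Now use the reflection $z\mapsto i\pi-z$ of $\Omega_\pi$. We have $t(2\pi i-u)=t(u)$ and $h(2\pi i-u)=[-iu]/[2\pi]$. So \eqref{half} gives
\[
\det t(z_j-\bar w_l)=[2\pi]^{k^2}\langle\Psi_{i\pi-\bz},\Psi_{i\pi-\bw}\rangle\prod_{j,l}\frac1{[-i(z_j-\bar w_l)]}.
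\]
Each factor in the last product is a multiple of the Szeg\H o kernel of $\Omega_b$. It has the form $g(z)\overline{g(w)}/(1-y(z)\overline{y(w)})$, where $y$ maps $\Omega_b$ conformally onto the unit disc. Hence the product equals
\[
\prod_jg(z_j)\overline{g(w_j)}\;e^{\langle a(\bz),a(\bw)\rangle},\qquad
a(\bz)=\Big(r^{-1/2}\sum_jy(z_j)^r\Big)_{r\ge1}\in\ell^2.
\]
Let $\mathsf e(a)$ be the exponential vectors of the bosonic Fock space, $\langle\mathsf e(a),\mathsf e(a')\rangle=e^{\langle a,a'\rangle}$. We have shown that $\langle\mathsf k_\bw,\mathsf k_\bz\rangle=\langle\Xi_\bz,\Xi_\bw\rangle$, where $\Xi_\bz$ is a scalar multiple of $\Psi_{i\pi-\bz}\otimes\mathsf e(a(\bz))$.

Write $f=\sum_{r\ge0}f_ry^r$ and $c=(\sqrt r\,\bar f_r)_{r\ge1}$. Then $\|c\|^2=\cE_*(\vp)$ and $\sum f(z_j)=kf_0+\langle a(\bz),c\rangle$. The Weyl operator $U_c\mathsf e(a)=e^{-\|c\|^2/2-\langle a,c\rangle}\mathsf e(a+c)$ is unitary, and the second expression in \eqref{el} is
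\[
e^{-2ik\Im f_0}e^{\|c\|^2/2}\langle(1\otimes U_c)\Xi_\bz,\Xi_\bw\rangle.
\]
The Cauchy-Schwarz inequality, applied to linear combinations, proves \eqref{wedge}.

Complex conjugation and the change $f\to-f$ give an operator $Z_-$ with the same bound and with $M_-^{1/2}Z_-M_-^{1/2}=e^{\bar f}M_-e^{-f}$. Let $Z=Z_-\oplus Z_+$, so that $\|{\wedge^k}Z\|\le e^{\cE_*(\vp)}$. Let $BF=(M_-^{1/2}F,\,M_+^{1/2}e^{-i\psi}F)$ for $F\in L^2(I)$. Then
\[
1+V_\psi=B^*B,\qquad e^{\bar f}(1+V_{\psi+i\vp})e^{-f}=B^*ZB.
\]
Since $B$ is injective, $1+V_\psi$ is positive and invertible. Write $B=U|B|$ with $U$ isometric, and let $v=e^{f-\bar f}$, which is unimodular. The operator $1+V_{\psi+i\vp}$ is similar to $(v|B|\bar v)(vU^*ZU)|B|$. The outer factors are invertible and differ from $1$ by trace class operators, hence the middle factor also differs from $1$ by one. Thus
\[
\cD(\psi+i\vp)=\cD(\psi)\det(vU^*ZU).
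\]
The last determinant is a limit of determinants of finite-dimensional compressions, so its modulus is at most $\sup_k\|{\wedge^k}Z\|$. This proves \eqref{key}.

Finally, $1+\tilde V$ is $B^*ZB$ multiplied on both sides by unimodular functions. So $\|{\wedge^k}(1+\tilde V)\|\le(2\sup m)^ke^{\cE_*(\vp)}$ for all $k$. The last assertion follows from $s_j(\tilde V)\le1+s_j(1+\tilde V)$. $\Box$

\subsection{The thermodynamic limit}
\begin{lemma}\label{L3}
$P(n)=\E\,\cD(np+i\vp)/\det(1+K)_{L^2(I)}$.
\end{lemma}
\pf For fixed $\vp$, the determinants in Lemma \ref{L1} converge to those on $L^2(I)$, by the Fredholm series and Hadamard's inequality. The limit of the denominator is positive because $m>0$. It remains to find an integrable majorant for the numerator, in which $V$ may be replaced by $\tilde V$.

The kernel $\tilde V$ is analytic near $J\times J$ and is bounded there by $Ce^{\|\vp\|}$, as $n$ is fixed. Expand it in Legendre polynomials on $J$, and keep the degrees less than $k=\lceil C'(1+\|\vp\|)\rceil$ in each variable. If $C'$ is large, the remainder has trace norm at most $1$ on $L^2(\mu_L)$. On polynomials of degree less than $k$, the restriction map $L^2(J)\to L^2(\mu_L)$ has norm at most $Ck^2$. We apply Lemma \ref{L2} on $J$ and the inequality $|\det(1+X+X')|\le\det(1+|X|)\det(1+|X'|)$ of \cite{SS}. This gives
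\[
|\det(1+\tilde V)_{L^2(\mu_L)}|\le e\prod_{j\le k}(1+Ck^4s_j)\le(Ck)^{4k}e^{\cE_*(\vp)},
\]
with $\cE_*$ taken on $J$. The right side is integrable by \eqref{int} and H\"older's inequality. $\Box$

\section{Positivity of $\eta$}
In the basis $e_k$ the form $\La$ has the matrix $1-\cK$. So \eqref{eta} has a unique solution, which is even. It satisfies $\La_\pi\eta=p'+\Sigma\eta$ on $I$, and therefore
\begin{equation}\label{star}
\eta=\tilde\psi_*,\qquad\mbox{where $\psi_*$ is the real phase with }\ \psi_*'=p'+\Sigma\eta.
\end{equation}
Call a real phase $\psi$ \emph{admissible} if $\beta_\psi>0$ on $[-1,1]$. By \eqref{beta}, this holds if $\psi'>0$ on $I$.

\begin{lemma}\label{L4}
The phase $\psi_*$ is admissible for all $q>0$ and $0\le\nu<1$.
\end{lemma}
\pf We use the factorization $\La=(1+K)\La_{2\pi}$. For $F$ supported on $I$,
\begin{equation}\label{out}
(\La_{2\pi}F)(u)=-\int_I\frac{F(v)\,dv}{16\pi\sinh^2((u-v)/4)},\qquad u\notin I.
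\end{equation}

1) $\nu\le1/2$. Here $1/m=1-Q$, where
\[
Q=\frac{\sinh(\pi\om(1-2\nu)/\nu)}{\sinh(\pi\om(1-\nu)/\nu)}\cdot\frac1{2\cosh\pi\om}
\]
has a nonnegative convolution kernel of mass at most $1/2$. The function $\beta_{\psi_*}$ depends continuously on $q$. It is positive for small $q$, since then $\psi_*'>0$. So it suffices to show that $\eta\ge0$ implies admissibility.

Let $\eta\ge0$, $\tau=\La_{2\pi}\eta$ and $\mu=p'-(1+K)\tau$. Both $\tau$ and $\mu$ are in $L^1(\R)$, and $\mu=0$ on $I$. Applying $1-Q$, we find
\[
\tau+\mu=\frac1{2\cosh(u/2)}+Q\mu.
\]
Off $I$ we have $\tau\le0$ by \eqref{out}, and the Neumann series gives $\mu\ge0$. The same equation then shows that $\tau$ has a positive lower bound on $I$. By \eqref{beta} with $b=2\pi$, so does $\eta/\sqrt{q^2-u^2}$.

2) $\nu>1/2$. Here the kernel of $-K$ is positive and has mass $2\nu-1<1$. Let $G(u,u')$ be the Green function of \eqref{eta} with the source $\delta_{u'}+\delta_{-u'}$. Expanding in the $e_k$, we obtain
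\[
G=\frac1\pi\ln\left|\frac{\sin\vt+\sin\vt'}{\sin\vt-\sin\vt'}\right|+\sin\vt\sin\vt'\,B_q(x,x').
\]
The function $B_q$ is symmetric, even in each variable, and analytic in $(x,x',q)$, and it tends to $0$ with $q$. Put $A_q(x')=2/\pi+(1-x'^2)B_q(1,x')$. Then
\begin{equation}\label{edge}
G=A_q(x')\frac{\sin\vt}{\sin\vt'}+O(\sin^3\vt),\qquad u\to\pm q.
\end{equation}

Differentiate $G$ in $q$ at fixed $u,u'$. The result is $F(x,x')/(\sin\vt\sin\vt')$, with $F$ symmetric, even and analytic, and $F(1,x')=A_q(x')/\sinh q$. As a function of $u$ it solves the homogeneous equation on $(-q,q)$. A solution of this form whose numerator vanishes at $x=\pm1$ lies in $H^{1/2}$, and so is zero. Hence $F$ has rank one, which gives the Hadamard-type formula
\begin{equation}\label{had}
\partial_qG=\frac{\pi A_q(x)A_q(x')}{2\sinh q\,\sin\vt\sin\vt'}.
\end{equation}

We show that $A_q>0$ on $[-1,1]$ for all $q$. This is true for small $q$. Otherwise take the first $q$ at which $A_q$ has a zero $x'$, necessarily with $|x'|<1$. By \eqref{had}, $G(\cdot,u')\ge0$. By \eqref{edge}, it vanishes to order $3/2$ at $\pm q$. Hence $\tau=\La_{2\pi}G(\cdot,u')-\delta_{u'}-\delta_{-u'}$ is continuous across $\pm q$. On $I$ it satisfies
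\[
\tau=-K(\tau+\delta_{u'}+\delta_{-u'})\ge-K\tau,
\]
and in particular it is continuous on $\R$. Off $I$, it is negative and increases with $|u|$, by \eqref{out}. So $\tau$ attains a negative minimum on $I$. At that point $\min\tau\ge(2\nu-1)\min\tau$, which is impossible.

Thus $G>0$ by \eqref{had}, and $\eta=\frac12\int G(\cdot,u')p'(u')du'$ is positive in $(-q,q)$. By \eqref{edge}, also $\beta_{\psi_*}(\pm1)=\frac12\int_I A_qp'/\sin\vt\,du>0$. $\Box$

\section{Differential identity and the Riemann-Hilbert problem}
In this section and the next, $\psi$ is an admissible phase and $f=f_\psi$. All estimates are uniform as long as $\psi$ is bounded in a fixed complex neighborhood of $I$ and $\beta_\psi$ is bounded away from $0$.

\subsection{Initial transformations}
We work in the variable $x$. Let $\Pi_\pm$ be the projections of $L^2(\R,dx)$ onto the Hardy spaces $H^2_\pm$. Define
\[
B_0=\Pi_-+\Pi_+e^{-in\psi}:L^2(-1,1)\to L^2(\R).
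\]
This map is injective, and $B_0^*B_0=1-S$, where
\[
S(x,y)=\frac{\mathbf f(x)^T\mathbf g(y)}{x-y},\qquad
\mathbf f=\begin{pmatrix}e^{in\psi}\\1\end{pmatrix},\quad
\mathbf g=\frac1{2\pi i}\begin{pmatrix}e^{-in\psi}\\-1\end{pmatrix}.
\]
Put $\cD_0(n\psi)=\det(1-S)>0$. For $\psi=x$ this is the sine-kernel determinant, and \cite{Kr,Ehr,DIKZ}
\begin{equation}\label{dyson}
\ln\cD_0(nx)=-\frac{n^2}8-\frac14\ln\frac n2+c_0+o(1),\qquad c_0=\frac1{12}\ln2+3\zeta'(-1).
\end{equation}

As in \cite{IIKS,DIZ}, let $\mathbf F=(1-S)^{-1}\mathbf f$ and $Y(z)=1-\int_{-1}^1\mathbf F\mathbf g^T(y-z)^{-1}dy$. Then $Y$ is analytic off $[-1,1]$, has determinant $1$, and has at most logarithmic singularities at $\pm1$. Its jump is $Y_+=Y_-(1-2\pi i\,\mathbf f\mathbf g^T)$. Partial fractions give $(1-S)\frac{\mathbf F}{y-z'}=Y(z')\frac{\mathbf f}{y-z'}$, and hence
\begin{equation}\label{res}
\int_{-1}^1\Big((1-S)^{-1}\frac{\mathbf f}{y-z'}\Big)\frac{\mathbf g^T}{y-z}\,dy=\frac{1-Y(z')^{-1}Y(z)}{z-z'}.
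\end{equation}
Let $\psi$ depend on a parameter, and denote the derivative by a dot. Then
\[
\dot S(x,y)=\frac n{2\pi}\oint\dot\psi(z)\frac{\mathbf f_1(x)\mathbf g_1(y)}{(z-x)(z-y)}dz,
\]
where the contour encircles $[-1,1]$ counterclockwise. So \eqref{res} yields the differential identity
\begin{equation}\label{diff}
(\ln\cD_0)^{\textstyle\cdot}=\frac n{2\pi}\oint\dot\psi\,(Y^{-1}Y')_{11}\,dz.
\end{equation}

Set $T=Ye^{inf\si_3}$, where from now on $\si_j$ are the Pauli matrices. Then $T(\infty)=1$ and
\[
T_+=T_-\begin{pmatrix}0&1\\-1&2e^{-n\tilde\psi}\end{pmatrix}\qquad\mbox{on }(-1,1).
\]

\subsection{Parametrices}
Outside two small discs centered at $\pm1$ we use $T_\infty=\big(\frac{z-1}{z+1}\big)^{\si_2/4}$. In the disc at $1$, let $\xi=\frac n2\beta_\psi(z)\sqrt{z^2-1}$ and
\[
T_1=\sqrt{\frac\pi2}\,T_\infty C^{-1}\xi^{\si_3/2}
\begin{pmatrix}H_0^{(1)}(\xi)&H_0^{(2)}(\xi)\\ \xi H_0^{(1)\prime}(\xi)&\xi H_0^{(2)\prime}(\xi)\end{pmatrix}e^{-i\xi\si_3},
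\qquad C=\begin{pmatrix}1&1\\i&-i\end{pmatrix}e^{-i\pi\si_3/4}.
\]
The factor $T_\infty C^{-1}\xi^{\si_3/2}$ is analytic in the disc. The matrix $T_1$ has the same jump as $T$, because $\xi_\pm=\pm in\tilde\psi/2$ and
\[
H_0^{(1)}(e^{i\pi}\xi)=-H_0^{(2)}(\xi),\qquad H_0^{(2)}(e^{i\pi}\xi)=H_0^{(1)}(\xi)+2H_0^{(2)}(\xi).
\]
On the boundary of the disc, the expansions of the Hankel functions give
\[
T_1T_\infty^{-1}=1+\frac i{8\xi}\,\frac{z-\si_2}{\sqrt{z^2-1}}\,(1+2\si_2)\si_3+O(n^{-2}).
\]
The parametrix at $-1$ is obtained from the symmetry $T(z)\mapsto\si_1T(-z)\si_1$, which replaces $\tilde\psi(x)$ by $\tilde\psi(-x)$.

Let $R$ be $T$ times the inverse of the parametrix in each region. Its jumps are $1+O(1/n)$ on the circles, and they are exponentially close to $1$ on the rest of the interval. The Neumann series gives, at a fixed distance from these contours and outside the discs,
\begin{equation}\label{R}
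T=RT_\infty,\qquad R=1-\frac i{8n}\sum_\pm\frac{(1\mp\si_2)\si_3}{\beta_\psi(\pm1)(z\mp1)}+O(n^{-2}).
\end{equation}
In particular, $T$ and $T^{-1}$ are bounded, uniformly in $n$, outside any neighborhood of $[-1,1]$.

\subsection{Evaluation of the differential identity}
\begin{lemma}\label{L5}
As $n\to\infty$,
\[
\ln\cD_0(n\psi)=-n^2\cE(\psi)-\frac14\ln\frac n2-\frac18\ln\big(\beta_\psi(1)\beta_\psi(-1)\big)+c_0+o(1).
\]
\end{lemma}
\pf The segment joining the phases $x$ and $\psi$ consists of admissible phases. Along it, \eqref{R} gives
\[
(Y^{-1}Y')_{11}=-inf'+\frac i{8n}\sum_\pm\frac1{\beta_\psi(\pm1)(z\mp1)\sqrt{z^2-1}}+O(n^{-2}).
\]
In \eqref{diff}, the first term contributes $-\frac{n^2}{2\pi}\int\tilde\psi\dot\psi'dx=-n^2\dot\cE$. By \eqref{beta}, the second contributes $-\frac18\sum_\pm\dot\beta_\psi(\pm1)/\beta_\psi(\pm1)$. Integrate along the segment and use \eqref{dyson}. $\Box$

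\section{Asymptotics of $\cD/\cD_0$}
Put $\alpha_L=\frac1{2\pi}\int\tilde\psi e^{-u}du$, $\alpha_R=\frac1{2\pi}\int\tilde\psi e^{u}du$ and $\alpha_\psi=\sqrt{\alpha_L\alpha_R}$.

\begin{lemma}\label{L6}
As $n\to\infty$,
\[
\ln\frac{\cD(n\psi)}{\cD_0(n\psi)}=\Big(\frac14-\gamma\Big)\ln(n\alpha_\psi)+C_\nu+o(1).
\]
\end{lemma}
\pf We pass unitarily between the variables $x$, $u$ and $e^u$, treating functions as half-densities. Then $H^2_\pm$ are the Hardy spaces of the strips $\pm\Omega_\pi$. The translations of $u$ act unitarily on $L^2(\R,dx)=H^2_+\oplus H^2_-$, so functions of $\om$ act there too and commute with $\Pi_\pm$. On the real $u$-axis, $\Pi_\pm$ has the kernel $\pm i/\big(4\pi\sinh\frac{u-v\pm i0}2\big)$, that is, the symbol $1/(1+e^{\mp2\pi\om})$. Therefore $1+V_{n\psi}=B_0^*mB_0$, and
\begin{equation}\label{ratio}
\cD(n\psi)/\cD_0(n\psi)=\det(1+\Pi K\Pi),\qquad \Pi=B_0(1-S)^{-1}B_0^*.
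\end{equation}
Here $\Pi$ is the orthogonal projection onto the range of $B_0$.

\smallskip
1) \emph{A norm.} Choose $0<\delta<\pi/2$ so small that $K/W^2$ is bounded, where
$W^2=\cosh((\pi-2\delta)\om)/\cosh\pi\om$. Let $\|X\|_W$ be the trace norm of $WXW$. If $0\le X\le1$, then $1+X^{1/2}KX^{1/2}\ge\min(1,\inf m)>0$. Hence $1+KW^{-2}(WXW)$ has a uniformly bounded inverse. The logarithm of its determinant is thus Lipschitz for $\|\cdot\|_W$ on this convex set of $X$. So in \eqref{ratio} we may replace $\Pi$ by any orthogonal projection at $\|\cdot\|_W$-distance $o(1)$.

For $F\in H^2_+\oplus H^2_-$, the norm $\|WF\|$ equals the $L^2$ norm of $F$ on the union $\mathcal C$ of the four lines $\Im u=\pm\delta,\pm(\pi-\delta)$. So $\|X\|_W$ is the trace norm on $L^2(\mathcal C)$ of the kernel $X(u,u')$, which is analytic in $(u,\bar u')$. Cut $\mathcal C$ into unit segments. By Cauchy's formula, $\|X\|_W$ is at most a constant times the sum, over all pairs of segments, of $\sup|X(u,u')|$ over their $\delta/2$-neighborhoods. All pointwise bounds below refer to these neighborhoods.

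\smallskip
2) \emph{The kernel of $1-\Pi$.} Let $j=1$ for $z$ in the upper half-plane and $j=2$ in the lower one. Then $(B_0F)(z)=\int\mathbf g_jF(y-z)^{-1}dy$. By \eqref{res},
\[
(1-\Pi)(z,z')=\frac{i\operatorname{sgn}\Im z'}{2\pi}\,\Theta(z)\overline{\Theta(z')}\,
\frac{\big(T(\bar z')^{-1}T(z)\big)_{j'j}}{z-\bar z'},
\]
where $\Theta=e^{\mp inf}$ for $\pm\Im z>0$. Since $-2\Im f$ is the Poisson integral of $\tilde\psi\ge0$,
\[
|\Theta(u)|\le\exp(-cne^{-|\Re u|}).
\]
By \eqref{R}, $(T(\bar z')^{-1}T(z)-1)/(z-\bar z')$ is bounded. So replacing $T$ by $1$ changes the kernel, written in the variable $u$, by $O\big(|\Theta(u)\Theta(u')|e^{-(|\Re u|+|\Re u'|)/2}\big)$. The sum of this over the segments is $O(1/n)$.

What remains is block diagonal. The two blocks are complex conjugates of each other, and the block on $H^2_+$ has the kernel
\begin{equation}\label{block}
\frac{i\,\Theta(u)\overline{\Theta(u')}}{4\pi\sinh((u-\bar u')/2)}.
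\end{equation}
The Poisson formula gives $f=f(-\infty)-\alpha_Le^u+O(e^{2\Re u})$ for $\Re u\le1$, with $f(-\infty)$ real. There is a similar expansion at $+\infty$. Hence
\[
\Theta=c_L\Theta_L+c_R\Theta_R+\varepsilon,\qquad
\Theta_L=\exp(in\alpha_Le^u),\quad\Theta_R=\exp(-in\alpha_Re^{-u}),
\]
where $|c_L|=|c_R|=1$ and $|\varepsilon(u)|\le Cne^{-2|\Re u|}\exp(-cne^{-|\Re u|})$. The reciprocal of the denominator in \eqref{block} is $O(e^{-|\Re(u-u')|/2})$. So the terms containing $\varepsilon$, and the cross terms between $\Theta_L$ and $\Theta_R$, again sum to $O(1/n)$.

The functions $\Theta_L$, $\Theta_R$ are inner. Let $\Pi_L$, $\Pi_R$ be the projections onto $H^2_+\ominus\Theta_LH^2_+$ and $H^2_+\ominus\Theta_RH^2_+$. We have shown that $\Pi$ is within $O(1/n)$ of the direct sum of two copies of $\Pi_L+\Pi_R-1$.

\smallskip
3) \emph{Reduction to a Wiener-Hopf operator.} After a translation of $u$, we may assume that $n\alpha_L=n\alpha_R=e^a$, where $a=\ln(n\alpha_\psi)$. Write the elements of $H_+^2$ as $(2\pi)^{-1/2}\int_0^\infty g(s)e^{ivs}ds$, with $v=e^u$. Then $\Pi_L$ is the restriction to $s<e^a$. The function $g=s^{-1/2-i\om}$ corresponds to a multiple of $\Gamma(\frac12-i\om)(-iv)^{-1/2+i\om}$. So in the spectral representation given by the normalized functions $(-iv)^{-1/2+i\om}$, the projection $\Pi_L$ has the kernel
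\[
\frac{e^{i\Phi(\om)-i\Phi(\om')}}{2\pi i(\om-\om'-i0)},\qquad
\Phi=a\om-\varrho(\om),\quad\varrho=\arg\Gamma\big(\tfrac12+i\om\big).
\]
The involution $v\mapsto-1/v$ exchanges $\Pi_L$ with $\Pi_R$ and $\om$ with $-\om$. Hence
\[
(\Pi_L+\Pi_R-1)(\om,\om')=\frac{\sin(\Phi(\om)-\Phi(\om'))}{\pi(\om-\om')}.
\]

Let $\varrho_a$ be $\varrho$ times an even smooth cutoff function of $\om/a$, equal to $1$ for $|\om|\le a$. All derivatives of $\varrho_a$ are $O(\ln a)$, so $\lambda(\om)=\om-\varrho_a(\om)/a$ is a diffeomorphism for large $a$. We make two changes in the last kernel.

First we replace $\varrho$ by $\varrho_a$. Apart from the factors $e^{\pm ia(\om-\om')}$, the error is a smooth kernel with polynomially bounded derivatives, and it vanishes for $|\om|,|\om'|\le a$.

Next we replace $1/(\om-\om')$ by $\sqrt{\lambda'(\om)\lambda'(\om')}/(\lambda(\om)-\lambda(\om'))$. Apart from the factors $e^{\pm ia(\lambda(\om)-\lambda(\om'))}$, the error and its derivatives are $O(a^{-1}\ln a)$.

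The exponential factors amount to unitary conjugations commuting with $W$, and $W$ is a Schwartz function. So both errors are $o(1)$ in $\|\cdot\|_W$. The resulting operator is an orthogonal projection: it is the sine kernel of bandwidth $a$ in the variable $\lambda$. By step 1,
\[
\ln\frac{\cD(n\psi)}{\cD_0(n\psi)}=2\ln\det(m_a)_{L^2(-a,a)}+o(1),\qquad m_a=m\circ\lambda^{-1}.
\]

\smallskip
4) \emph{Evaluation.} For a real even symbol with $\ln m\in L^1\cap H^1$, the Kac-Akhiezer formula reads
\[
\ln\det(m)_{L^2(-a,a)}=2a\ell(0)+\int_0^\infty y\ell(y)^2dy+o(1).
\]
It is uniform when $\ln m$ is bounded in the Sobolev space $H^1$. Indeed, by the Borodin-Okounkov identity in the form of \cite{BC}, the error is $\ln\det(1-H_1H_2)$, where the $H_i$ are Hankel operators with Hilbert-Schmidt norms $O(a^{-1/2})$.

The functions $\ln m_a$ are bounded in $H^1$ and tend to $\ln m$ in $L^2$, hence in $H^{1/2}$. Therefore
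\[
\ln\det(m_a)_{L^2(-a,a)}=\frac1\pi\int_\R(a-\varrho')\ln m\,d\om+\int_0^\infty y\ell^2dy+o(1)
=2a\ell(0)+\frac{C_\nu}2+o(1).
\]
Finally, for $\om>0$ we have $m=(1+e^{-2\pi\om})(1-e^{-2\pi\om(1-\nu)/\nu})/(1-e^{-2\pi\om/\nu})$. Integrating the logarithm of each factor gives
\[
4\ell(0)=\frac16-\frac\nu{3(1-\nu)}+\frac\nu3=\frac14-\gamma.\qquad\Box
\]

\noindent{\bf Remark.} The number $2\ell(0)$ is the exponent found by Bleher and Fokin \cite{BF} for the six-vertex model with domain wall boundary conditions. It occurs here once for each end of the gap.

\section{Proof of Theorem 1}
Let $X=\frac1{2\pi}\int\eta\vp'du$. By \eqref{star},
\[
\E\,X\vp'(u)=\Sigma\eta(u)=\psi_*'(u)-p'(u),\qquad \E X^2=\frac1{2\pi}\langle\eta,\Sigma\eta\rangle.
\]
For real $s$, the Cameron-Martin formula gives
\[
\E\,\cD(np+i\vp)=\E\Big[\cD\big(np+i\vp+is(\psi_*-p)\big)e^{-sX-s^2\E X^2/2}\Big].
\]
For $s$ in a compact subset of $\mathbb C$, \eqref{key} bounds the integrand by $Ce^{\cE_*(\vp)+C\|\vp\|}$, which is integrable by \eqref{int}. So the right side is entire in $s$, and we may put $s=-in$.

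Write $\mathcal Z(\psi)=e^{\cE(\psi)}\cD(\psi)$. We have
\[
\cE(n\psi_*+i\vp)=n^2\cE(\psi_*)+inX-\cE(\vp),\qquad
\cE(\psi_*)-\frac12\E X^2=\frac1{4\pi}\langle\eta,\La\eta\rangle=\kappa.
\]
The terms linear in $X$ cancel, and Lemma \ref{L3} becomes the exact formula
\begin{equation}\label{exact}
P(n)=\frac{e^{-\kappa n^2}\mathcal Z(n\psi_*)}{\det(1+K)_{L^2(I)}}\;
\E\left[e^{\cE(\vp)}\frac{\mathcal Z(n\psi_*+i\vp)}{\mathcal Z(n\psi_*)}\right].
\end{equation}
By \eqref{key}, the expression in brackets is bounded in modulus by $e^{\cE_*(\vp)}$ for all $n$.

Fix a sample $\vp$, and consider the entire functions $F_n(s)=\mathcal Z(n\psi_*+s\vp)/\mathcal Z(n\psi_*)$. For bounded real $s$ and large $n$, the phases $\psi_*+s\vp/n$ are uniformly admissible by Lemma \ref{L4}. Lemmas \ref{L5} and \ref{L6} then show that $F_n\to1$ locally uniformly on $\R$. By \eqref{key}, the $F_n$ are locally bounded in $\mathbb C$, so $F_n(i)\to1$ by Vitali's theorem. By dominated convergence and \eqref{int}, the expectation in \eqref{exact} tends to $\det(1-\cK)^{-1/2}$.

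Since $\eta$ is even, $\alpha_{\psi_*}=\alpha$ and $\beta_{\psi_*}(\pm1)=\beta$. Lemmas \ref{L5} and \ref{L6} therefore give
\[
\ln\mathcal Z(n\psi_*)=-\gamma\ln n+c_0-\frac14\ln\frac\beta2+\Big(\frac14-\gamma\Big)\ln\alpha+C_\nu+o(1).
\]
Substituting this into \eqref{exact}, we obtain \eqref{main} with the constant \eqref{chi}. $\Box$

\begin{thebibliography}{99}
\bibitem{AK} A. G. Abanov, B. A. Khanikati, Emptiness formation in quantum fluids: a hydrodynamic solution, arXiv:2611.21581.
\bibitem{BC} E. Basor, Y. Chen, A note on Wiener-Hopf determinants and the Borodin-Okounkov identity, Integral Equations Operator Theory 45 (2003), 301--308.
\bibitem{BF} P. Bleher, V. Fokin, Exact solution of the six-vertex model with domain wall boundary conditions. Disordered phase, Commun. Math. Phys. 268 (2006), 223--284.
\bibitem{BKS} H. Boos, V. Korepin, F. Smirnov, Emptiness formation probability and quantum Knizhnik-Zamolodchikov equation, Nucl. Phys. B 658 (2003), 417--439.
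\bibitem{CCP} L. Cantini, F. Colomo, A. Pronko, Integral formulas and antisymmetrization relations for the six-vertex model, Ann. Henri Poincar\'e 21 (2020), 865--884.
\bibitem{CNS} N. Crawford, S. Ng, S. Starr, Emptiness formation probability, Commun. Math. Phys. 345 (2016), 881--922.
\bibitem{DIK} P. Deift, A. Its, I. Krasovsky, Asymptotics of the Airy-kernel determinant, Commun. Math. Phys. 278 (2008), 643--678.
\bibitem{DIKZ} P. Deift, A. Its, I. Krasovsky, X. Zhou, The Widom-Dyson constant for the gap probability in random matrix theory, J. Comput. Appl. Math. 202 (2007), 26--47.
\bibitem{DIZ} P. Deift, A. Its, X. Zhou, A Riemann-Hilbert approach to asymptotic problems arising in the theory of random matrix models, and also in the theory of integrable statistical mechanics, Ann. Math. 146 (1997), 149--235.
\bibitem{Ehr} T. Ehrhardt, Dyson's constant in the asymptotics of the Fredholm determinant of the sine kernel, Commun. Math. Phys. 262 (2006), 317--341.
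\bibitem{EFIK} F. Essler, H. Frahm, A. Its, V. Korepin, Integro-difference equation for a correlation function of the spin-1/2 Heisenberg XXZ chain, arXiv:cond-mat/9503142.
\bibitem{HZ} B. Huang, Z. Zhu, Quantum cost of emptiness in a one-dimensional Bose gas, arXiv:2611.16247.
\bibitem{IIKS} A. Its, A. Izergin, V. Korepin, N. Slavnov, Differential equations for quantum correlation functions, Int. J. Mod. Phys. B 4 (1990), 1003--1037.
\bibitem{IKW} A. Its, V. Korepin, A. Waldron, Probability of phase separation for the Bose gas with delta interaction, arXiv:cond-mat/9510068.
\bibitem{IK} A. Its, K. Kozlowski, On determinants of integrable operators with shifts, arXiv:1301.2221.
\bibitem{Iz} A. Izergin, Partition function of the six-vertex model in a finite volume, Sov. Phys. Dokl. 32 (1987), 878--879.
\bibitem{KA} B. A. Khanikati, A. G. Abanov, Emptiness formation in the Lieb-Liniger gas: hydrodynamic instantons and a conjectured rate function, arXiv:2608.26640.
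\bibitem{KMST1} N. Kitanine, J. M. Maillet, N. Slavnov, V. Terras, Emptiness formation probability of the XXZ spin-1/2 Heisenberg chain at $\Delta=1/2$, J. Phys. A 35 (2002), L385.
\bibitem{KMST2} N. Kitanine, J. M. Maillet, N. Slavnov, V. Terras, Large distance asymptotic behaviour of the emptiness formation probability of the XXZ spin-1/2 Heisenberg chain, J. Phys. A 35 (2002), L753--L758.
\bibitem{Kor82} V. Korepin, Calculation of norms of Bethe wave functions, Commun. Math. Phys. 86 (1982), 391--418.
\bibitem{Kor87} V. Korepin, Dual field formulation of quantum integrable models, Commun. Math. Phys. 113 (1987), 177--190.
\bibitem{KLNS} V. Korepin, S. Lukyanov, Y. Nishiyama, M. Shiroishi, Asymptotic behavior of the emptiness formation probability in the critical phase of XXZ spin chain, Phys. Lett. A 312 (2003), 21--26.
\bibitem{Koz} K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, Commun. Math. Phys. 357 (2018), 1009--1069.
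\bibitem{Kr} I. Krasovsky, Gap probability in the spectrum of random matrices and asymptotics of polynomials orthogonal on an arc of the unit circle, Int. Math. Res. Not. 2004, 1249--1272.
\bibitem{SS} E. Seiler, B. Simon, An inequality among determinants, Proc. Nat. Acad. Sci. USA 72 (1975), 3277--3278.
\bibitem{Sl} N. Slavnov, Integral equations for the correlation functions of the quantum one-dimensional Bose gas, arXiv:solv-int/9812028.
\bibitem{W} H. Widom, The strong Szeg\H o limit theorem for circular arcs, Indiana Univ. Math. J. 21 (1971), 277--283.
\bibitem{YY} C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic spin-spin interactions. I, II, Phys. Rev. 150 (1966), 321--339.
\end{thebibliography}
\end{document}
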